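\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{examples}{Examples}[section]
\newtheorem{assumption}{Assumption}[section]

\numberwithin{equation}{section}

\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Subelliptic Laplacians for Anosov flows]{Spectral gaps and subelliptic Laplacians for Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sum of the leafwise Laplacians along the strong stable and strong unstable foliations of an Anosov flow. Its coefficients are in general not differentiable, so H\"ormander's bracket condition has no meaning for it. For flows of class $C^1$ we show that this operator has a spectral gap if and only if the two foliations are not jointly integrable. For transitive flows of class $C^\infty$, in every dimension and without bunching, contact or volume assumptions, the same condition is equivalent to a subelliptic estimate, to discreteness of the spectrum and to boundedness of the heat kernel. The second result fails in class $C^{1+\beta}$.
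\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}

We consider Anosov flows on closed manifolds, \cite{Anosov, FH, Plante}, and the self-adjoint operator obtained by adding the Laplacians along the strong stable and the strong unstable leaves. The associated diffusion moves tangentially to the hyperplane field $E^s\oplus E^u$. It can spread in the flow direction only because quadrilaterals with stable and unstable sides fail to close. We settle the problem whether this failure can take the place of the bracket condition in H\"ormander's subelliptic estimate.

For smooth vector fields the bracket condition gives subelliptic estimates and Poincar\'e inequalities, \cite{FP, Hormander, Jerison}, and this covers contact Anosov flows. There are extensions to vector fields of limited regularity, see for instance \cite{BBP, MM}, but they need enough derivatives to form the brackets. The field $E^s\oplus E^u$ of a smooth Anosov flow is in general only H\"older continuous. Already for volume preserving flows in dimension three it is Lipschitz only for contact flows and constant roof suspensions, \cite{FoulonHasselblatt}; see \cite{LXZ} for a recent extension to partially hyperbolic maps. On the other hand, the geometric consequence of the bracket condition survives: if the strong foliations are not jointly integrable, then any two points can be joined by a path with stable and unstable legs, \cite{BPW}.

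Laplacians along one invariant foliation have been studied in \cite{Hamenstaedt, Yue}, and a leafwise pseudodifferential calculus was recently developed in \cite{LP}. For the cohomological equation, H\"ormander's theorem was used in \cite{KK} when the foliations are smooth, and it was replaced by accessibility in \cite{Wilkinson}. The latter results concern pointwise regularity and give no $L^2$ estimate in terms of the leafwise energies. Quantitative forms of joint non-integrability underlie the mixing results in \cite{Dolgopyat}, for $C^1$ foliations, and in \cite{TZ}, in dimension three. We know of no earlier spectral gap or subelliptic estimate for the operator considered here that covers a nondifferentiable $E^s\oplus E^u$.

We define the operator by closing a leafwise Dirichlet integral, as is done for the unstable direction in \cite{AH}. A Fourier transform along the flow then leads to magnetic Laplacians with large coupling constant and continuous potential. The usual lower bounds, \cite{HM}, need a magnetic field which is a function, and flux quantization can make such operators behave unexpectedly, \cite{CF}. We use instead the Jacobian identity from Ginzburg--Landau theory, cf. \cite{JS}. It shows that a state of small energy forces small circulations around most loops. For smooth flows we combine this with a version of Journ\'e's interpolation argument, \cite{Journe}, which tolerates errors and exceptional sets; versions on large sets appear in \cite{delaLlave, NT}. The last step is an alternative between smoothness and roughness along unstable leaves, of the kind used in dimension three in \cite{TZ}.

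In Section \ref{S:forms} we work with an arbitrary continuous hyperplane field that is transverse to a flow and invariant under it. We show that its Dirichlet integral satisfies a Poincar\'e inequality precisely when the field is not integrable, Theorem \ref{T:gap}. In Section \ref{S:Anosov} we specialize to Anosov flows, Theorem \ref{T:C1}, and state our main result, Theorem \ref{T:main}: for transitive $C^\infty$ Anosov flows, joint non-integrability is equivalent to subellipticity. Heat kernel and eigenvalue bounds follow, Corollary \ref{C:heat}. The main result is reduced to a local estimate, Proposition \ref{P:local}, whose proof occupies Sections \ref{S:loops}, \ref{S:approx} and \ref{S:regularity}. In Section \ref{S:low} we construct flows of class $C^{1+\beta}$ which have a spectral gap but are not subelliptic, Theorem \ref{T:low}. Appendix \ref{S:poly} collects the facts on polynomials that we need.

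\section{Dirichlet forms and spectral gaps}\label{S:forms}

No hyperbolicity is needed in this section. Let $M$ be a closed connected smooth Riemannian manifold of dimension $n+1$, $n\geq 2$, with normalized volume $\mu$.

\begin{assumption}\label{A:1}
We are given a $C^1$ vector field $X$ on $M$ with flow $(\phi_t)$ and a continuous $1$-form $\alpha$ such that $\alpha(X)=1$ and $\phi_t^\ast\alpha=\alpha$ for all $t$. The dual of the bundle $H=\ker\alpha$ carries a continuous Euclidean norm.
\end{assumption}

We write $d_Hu$ for the restriction of $du$ to $H$ and set
\begin{equation}\label{E:form}
\mathcal{E}(u):=\int_M|d_Hu|^2\,d\mu,\quad u\in C^1(M).
\end{equation}

Let $Q\subset\mathbb{R}^n$ be an open cube and $\sigma$ a smooth embedding of a neighborhood of $\overline{Q}$ into $M$ that is transverse to $X$. We call the local $C^1$ diffeomorphism $\Psi(x,t):=\phi_t(\sigma(x))$ on $Q\times\mathbb{R}$ a \emph{flow chart}. By invariance,
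\[\Psi^\ast\alpha=dt-A,\qquad A=\sum_{j=1}^nA_j(x)\,dx_j,\]
with $A$ continuous on $\overline{Q}$ and independent of $t$. The fields $Y_j:=\partial_j+A_j\partial_t$ span $\Psi^\ast H$. For $t$ in a bounded interval, $\Psi$ has bounded multiplicity and $\sum_j|Y_j(u\circ\Psi)|^2$ is comparable to $|d_Hu|^2\circ\Psi$. Under the unitary Fourier transform in $t$ the fields $Y_j$ become the components of
\[D_\lambda v:=dv+i\lambda Av,\quad \lambda\in\mathbb{R}.\]

We call $\alpha$ \emph{closed} if in every flow chart $dA=0$ in the sense of distributions. In a given chart this holds if and only if $A$ has a $C^1$ primitive, and if and only if $\oint_\gamma A=0$ for all polygonal loops $\gamma$ in $Q$.

\begin{proposition}
Under Assumption \ref{A:1} the form \eqref{E:form} is closable on $L^2(M,\mu)$. Its closure $(\mathcal{E},\mathcal{D}(\mathcal{E}))$ is a strongly local regular Dirichlet form.
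\end{proposition}

\begin{proof}
Suppose that $u_k\to0$ and $d_Hu_k\to\xi$ in $L^2$. Since $A$ does not depend on $t$, we have $\int\psi\,Y_j(u_k\circ\Psi)=-\int(u_k\circ\Psi)\,Y_j\psi\to0$ for all $\psi\in C_c^1(Q\times\mathbb{R})$. Hence $\xi=0$. The other claims follow from the chain rule and \cite[Theorems 3.1.1 and 3.1.2]{FOT}.
\end{proof}

We denote the generator by $\mathcal{L}$ and the semigroup by $(P_t)_{t>0}$.

\begin{theorem}\label{T:gap}
Let Assumption \ref{A:1} hold. There is a constant $C$ such that
\begin{equation}\label{E:Poincare}
\int_M\Big|u-\int_Mu\,d\mu\Big|^2d\mu\leq C\,\mathcal{E}(u),\quad u\in\mathcal{D}(\mathcal{E}),
\end{equation}
if and only if $\alpha$ is not closed.
\end{theorem}

The proof rests on an identity in which $A$ is never differentiated.

\begin{lemma}\label{L:identity}
Let $A$ be a bounded measurable real $1$-form and $v$ a complex Lipschitz function on a Euclidean domain. Put
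\[S:=\{|v|<\tfrac12\},\quad w:=\frac{v}{\max(|v|,\frac12)},\quad j:=\Imag(\bar wD_\lambda w),\quad \vartheta:=\Imag(\bar w\,dw).\]
Then $|w|\leq1$, $|w|=1$ outside $S$, and
\begin{equation}\label{E:identity}
\lambda|w|^2A=j-\vartheta,\qquad d\vartheta=\Imag(\overline{D_\lambda w}\wedge D_\lambda w)+\lambda A\wedge d|w|^2.
\end{equation}
Moreover, almost everywhere,
\begin{equation}\label{E:pointwise}
|d|v||\leq|D_\lambda v|,\qquad |j|\leq|D_\lambda w|\leq4|D_\lambda v|,\qquad |d|w|^2|\leq4\cdot\mathbf{1}_S|D_\lambda v|.
\end{equation}
\end{lemma}

\begin{proof}
The first identity is the definition of $D_\lambda$. For Lipschitz $w$ we have $d\vartheta=\Imag(d\bar w\wedge dw)$. Inserting $dw=D_\lambda w-i\lambda Aw$ gives
\[d\bar w\wedge dw=\overline{D_\lambda w}\wedge D_\lambda w+i\lambda A\wedge(\bar wD_\lambda w+w\overline{D_\lambda w}),\]
and the last bracket equals $d|w|^2$. The first bound in \eqref{E:pointwise} follows from $|v|\,d|v|=\mathrm{Re}(\bar vD_\lambda v)$. The others follow from it by the product rule.
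\end{proof}

\begin{lemma}\label{L:magnetic}
Let $A$ be a bounded measurable $1$-form on a cube $Q$ with $dA\neq0$. There is $c>0$ such that
\[\int_Q|D_\lambda v|^2\geq c\int_Q|v|^2\quad\text{for all $|\lambda|\geq1$ and $v\in C^1(\overline{Q})$.}\]
\end{lemma}

\begin{proof}
Choose a smooth $(n-2)$-form $\psi$ with compact support in $Q$ such that $b:=\int A\wedge d\psi\neq0$. Normalize $\int_Q|v|^2=|Q|$ and put $E:=\int_Q|D_\lambda v|^2$. The ordinary Poincar\'e inequality for $|v|$ gives $\int_Q(|v|-1)^2\leq CE$, hence $|S|\leq CE$. By \eqref{E:identity}, \eqref{E:pointwise} and an integration by parts,
\[\Big|\lambda\int|w|^2A\wedge d\psi\Big|\leq\Big|\int j\wedge d\psi\Big|+\Big|\int d\vartheta\wedge\psi\Big|\leq C\big(E^{1/2}+E+|\lambda||S|^{1/2}E^{1/2}\big).\]
The integral on the left differs from $b$ by at most $C|S|$. Therefore $|b|\leq C(E^{1/2}+E)$, and $E$ is bounded away from zero.
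\end{proof}

\begin{lemma}\label{L:weak}
Suppose that $\alpha$ is not closed. Let $(g_k)\subset C^1(M)$ be bounded in $L^1$, with $\int g_k\,d\mu=c$ and $\|d_Hg_k\|_{L^1}\to0$. Then $g_k\mu\to c\mu$ weakly.
\end{lemma}

\begin{proof}
We may assume that $g_k\mu$ converges weakly to a measure $\nu$. For $\eta\in C_c^\infty(\mathbb{R})$ let $g_k^\eta:=\int\eta(s)\,g_k\circ\phi_s\,ds$. Then $Xg_k^\eta=-g_k^{\eta'}$, and $\|d_Hg_k^\eta\|_{L^1}\to0$ because $H$ is invariant. So $(g_k^\eta)_k$ is bounded in $W^{1,1}(M)$. Its weak limit is determined by $\nu$, hence it converges in $L^1$ to a function $G^\eta$, and
\begin{equation}\label{E:G}
dG^\eta=-G^{\eta'}\alpha.
\end{equation}
If all $G^\eta$ are in $L^p$, then by \eqref{E:G} all are in $W^{1,p}$. Repeated use of Sobolev's theorem shows that all are continuous, hence of class $C^1$. By \eqref{E:G} they are constant along piecewise $C^1$ curves tangent to $H$.

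Choose a flow chart and a polygonal loop based at some $x_0\in Q$ with $\oint A\neq0$. Shrinking it towards $x_0$, we obtain loops whose circulations fill an interval. Their lifts tangent to $H$ show that $G^\eta$ is constant on the orbit of $\sigma(x_0)$. So the set of points on whose entire orbit $G^{\eta'}$ vanishes is not empty. This set is closed, invariant under the flow and saturated by curves tangent to $H$. The last two properties make it open, so it equals $M$. By \eqref{E:G} every $G^\eta$ is constant. Letting $\eta$ tend to the Dirac mass at $0$, we see that $\nu$ is a multiple of $\mu$.
\end{proof}

We can now prove Theorem \ref{T:gap}.

\begin{proof}
Suppose that $\alpha$ is not closed and that \eqref{E:Poincare} fails. Then there are real $u_k\in C^1(M)$ with mean zero, $\|u_k\|_{L^2}=1$ and $\mathcal{E}(u_k)\to0$. Lemma \ref{L:weak}, applied to $u_k$ and to $u_k^2$, shows that $u_k\to0$ weakly in $L^2$ and $u_k^2\mu\to\mu$ weakly.

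Take a flow chart with $dA\neq0$ and $\chi\in C_c^\infty(\mathbb{R})$ with $\int\chi^2=1$. Put $w_k(x,t):=\chi(t)u_k(\Psi(x,t))$. The image of $\mathbf{1}_Q\chi^2\,dx\,dt$ under $\Psi$ has a bounded density which is continuous outside a compact null set. The same holds with $\chi'$ in place of $\chi$. Since $Y_jw_k=\chi\,Y_j(u_k\circ\Psi)+A_j\chi'\,u_k\circ\Psi$, we obtain
\[\|w_k\|_{L^2}^2\to|Q|,\qquad\limsup_k\sum_j\|Y_jw_k\|_{L^2}^2\leq\|A\|_\infty^2|Q|\int\chi'^2.\]
For $|\lambda|\leq1$ the Fourier transforms $\hat w_k(\cdot,\lambda)$ are bounded in $W^{1,2}(Q)$, uniformly in $k$ and $\lambda$, and they tend to zero weakly. By Rellich's theorem and dominated convergence these frequencies do not contribute to $\lim_k\|w_k\|_{L^2}^2$. For $|\lambda|\geq1$ we use Lemma \ref{L:magnetic}. Plancherel's theorem gives $c\leq\|A\|_\infty^2\int\chi'^2$. This is false if $\chi$ is spread over a long enough interval.

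Now let $\alpha$ be closed and $\varepsilon>0$. Dirichlet's approximation theorem in $H^1(M;\mathbb{R})$ gives an integer $q\geq1$ and a smooth closed form $\omega$ with $\|\omega\|_\infty\leq\varepsilon$ such that $q\alpha+\omega$ has integer periods. The function $u=\exp(2\pi i\int(q\alpha+\omega))$ is of class $C^1$, and
\[|u|=1,\qquad\mathcal{E}(u)\leq C\varepsilon^2,\qquad|u\circ\phi_{1/(2q)}+u|\leq C\varepsilon.\]
The Jacobian of $\phi_{1/(2q)}$ is bounded above and below independently of $q$. So $u$ is not close to a constant in $L^2$, and \eqref{E:Poincare} fails.
\end{proof}

Discreteness of the spectrum, in contrast, is a local matter.

\begin{proposition}\label{P:noncompact}
If $dA=0$ in some flow chart, then $\mathcal{L}$ does not have compact resolvent.
\end{proposition}

\begin{proof}
Write $A=dF$, and let $\chi\neq0$ be a test function supported in a set on which $\Psi$ is injective. The functions $\chi\,e^{i\lambda(t-F(x))}$ have constant norm and constant energy, and they tend to zero weakly as $\lambda\to\infty$.
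\end{proof}

\section{Anosov flows}\label{S:Anosov}

A flow $(\phi_t)$ generated by a nowhere vanishing $C^1$ vector field $X$ is \emph{Anosov} if there is a continuous invariant splitting $TM=E^s\oplus\mathbb{R}X\oplus E^u$ such that $d\phi_t|_{E^s}$ and $d\phi_{-t}|_{E^u}$ decay exponentially as $t\to\infty$. The bundles $E^s$ and $E^u$ are tangent to the strong stable and strong unstable foliations. We write $\nabla^s$ and $\nabla^u$ for the gradients along their leaves.

Let $\alpha$ be the $1$-form with $\alpha(X)=1$ and kernel $H=E^s\oplus E^u$. Assumption \ref{A:1} holds with $|d_Hu|^2:=|\nabla^su|^2+|\nabla^uu|^2$, so that
\[\mathcal{E}(u)=\int_M\big(|\nabla^su|^2+|\nabla^uu|^2\big)\,d\mu,\]
and $\mathcal{L}$ is the form sum of the two leafwise Laplacians. The strong foliations are \emph{jointly integrable} if $H$ is tangent to a foliation. This is equivalent to $\alpha$ being closed, see \cite{Plante}, and we use it only in this form. Theorem \ref{T:gap} gives the following.

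\begin{theorem}\label{T:C1}
For a $C^1$ Anosov flow, the Poincar\'e inequality \eqref{E:Poincare} holds if and only if the strong foliations are not jointly integrable.
\end{theorem}

Our main result concerns smooth flows. By $H^s(M)$ we denote the usual Sobolev space of order $s$.

\begin{theorem}\label{T:main}
For a transitive $C^\infty$ Anosov flow the following are equivalent.
\begin{enumerate}
\item[(i)] The strong foliations are not jointly integrable.
\item[(ii)] There are $s>0$ and $C$ such that
\begin{equation}\label{E:subelliptic}
\|u\|_{H^s(M)}^2\leq C\big(\mathcal{E}(u)+\|u\|_{L^2}^2\big),\quad u\in\mathcal{D}(\mathcal{E}).
\end{equation}
\item[(iii)] For every $t>0$ the operator $P_t$ has a bounded kernel $p_t$.
\item[(iv)] The operator $\mathcal{L}$ has compact resolvent.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:heat}
Under these conditions, with $d:=(n+1)/s$, we have $p_t\leq Ct^{-d/2}$ for $t\leq1$ and $\|p_t-1\|_\infty\leq Ce^{-ct}$ for $t\geq1$. The $j$-th positive eigenvalue of $-\mathcal{L}$ is at least $cj^{2/d}$.
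\end{corollary}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(i)] The volume $\mu$ need not be invariant. Statements (ii), (iii) and (iv) in Theorem \ref{T:main} and inequality \eqref{E:Poincare} do not depend on the choice of the metric.
\item[(ii)] The exponent $s$ given by the proof is small, and we do not determine its best value. The reduction to magnetic operators uses the flow. We make no claim about general partially hyperbolic diffeomorphisms.
\end{enumerate}
\end{remark}

\begin{examples}
For geodesic flows in negative curvature $\alpha$ is a smooth contact form, and \eqref{E:subelliptic} is classical with $s=1/2$. Theorem \ref{T:main} applies to every sufficiently $C^1$-small smooth perturbation of such a flow, such as small time changes and weak magnetic or thermostat flows. Indeed, transitivity persists, and so does the existence of a quadrilateral that does not close.
\end{examples}

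Theorem \ref{T:main} follows from a local estimate.

\begin{proposition}\label{P:local}
Consider a transitive $C^\infty$ Anosov flow for which $\alpha$ is not closed, and fix a flow chart. There are $K\in\mathbb{N}$ and $r_0>0$ such that
\begin{equation}\label{E:local}
\int_B|D_\lambda v|^2\geq r^{-1}\int_B|v|^2
\end{equation}
for all balls $B\subset Q$ of radius $r<r_0$, for $|\lambda|=r^{-K}$ and for all $v\in C^1(\overline{B})$.
\end{proposition}

We first derive the theorem and the corollary from it.

\begin{proof}
Assume (i). By a partition of unity it suffices to prove \eqref{E:subelliptic} for $w\in C_c^1(Q\times\mathbb{R})$ supported in a fixed compact set. Let $v=\hat w(\cdot,\lambda)$ and $s:=1/(2K)$. For large $|\lambda|$ we cover the support of $v$ by balls of radius $|\lambda|^{-1/K}$ with bounded overlap. Summing \eqref{E:local}, we obtain for all $\lambda$
\[|\lambda|^{2s}\|v\|_{L^2}^2\leq C\big(\|D_\lambda v\|_{L^2}^2+\|v\|_{L^2}^2\big).\]
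Since $\|v\|_{H^1}\leq\|D_\lambda v\|_{L^2}+C(1+|\lambda|)\|v\|_{L^2}$, interpolation gives the same bound for $\|v\|_{H^s}^2$. Integrating over $\lambda$ proves (ii).

Assume (ii); we may take $s\leq1$. Then $\mathcal{D}(\mathcal{E})$ embeds in $L^{2d/(d-2)}$. By \cite[Section 2.4]{Davies} this gives $p_t\leq Ct^{-d/2}$ for $t\leq1$, hence (iii). Under (iii) the operators $P_t$ are Hilbert--Schmidt, which gives (iv). Proposition \ref{P:noncompact} shows that (iv) implies (i).

The bound for $t\geq1$ in the corollary follows from the bound for $t\leq1$ and \eqref{E:Poincare}. The eigenvalue bound follows from \eqref{E:Poincare}, \eqref{E:subelliptic} and the min-max principle.
\end{proof}

\section{Circulations around quadrilaterals}\label{S:loops}

In this section and the next two the flow is transitive and of class $C^\infty$, and a flow chart is fixed. We use the following standard facts, see \cite{Anosov, FH, Plante}. Statements about unstable leaves also hold for stable leaves after reversing time.

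\begin{theorem}\label{T:facts}\mbox{}
\begin{enumerate}
\item[(i)] The strong leaves are of class $C^\infty$, and the local leaves depend continuously on their base points in the $C^\infty$ topology.
\item[(ii)] The local holonomies of the weak stable and weak unstable foliations are absolutely continuous, with Jacobians bounded above and away from zero.
\item[(iii)] The unstable Jacobian of $\phi_{-t}$, $t\geq0$, varies by a uniformly bounded factor on each unit ball of a strong unstable leaf.
\item[(iv)] If $V$ is a nonempty open subset of a strong unstable leaf, then $\bigcup_{t\geq t_0}\phi_tV$ is dense in $M$ for every $t_0$.
\end{enumerate}
\end{theorem}

The weak foliations cut out two transverse foliations $\mathcal{U}$ and $\mathcal{S}$ of $Q$, of dimensions $n_u$ and $n_s$. A local leaf of $\mathcal{U}$ is the projection of a strong unstable disc $\{t=F(x)\}$, which is tangent to $H$. So $dF=A$ along this leaf, and likewise for $\mathcal{S}$. Hence \emph{along each local leaf of $\mathcal{U}$ or $\mathcal{S}$ the form $A$ has a primitive whose derivatives of each order are uniformly bounded.}

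Given $z\in Q$, we use linear coordinates $(a,b)\in\mathbb{R}^{n_u}\times\mathbb{R}^{n_s}$ centered at $z$, with axes tangent to $\mathcal{U}(z)$ and $\mathcal{S}(z)$. They can be chosen uniformly equivalent to the given coordinates. The nearby local leaves are graphs over $a$ and over $b$, respectively, with uniformly bounded derivatives of each order. Within distance $r$ of $z$ their slopes are at most $\kappa=\kappa(r)$, where $\kappa(r)\to0$ as $r\to0$.

Let $[a,b]$ be the intersection of two local leaves: the $\mathcal{S}$-leaf through the point of $\mathcal{U}(z)$ with first coordinate $a$, and the $\mathcal{U}$-leaf through the point of $\mathcal{S}(z)$ with second coordinate $b$. We call
\[\Pi(z,\rho):=\{[a,b]:|a|_\infty,|b|_\infty\leq\rho\}\]
a \emph{rectangle}. Its subsets with fixed $b$ are its \emph{$\mathcal{U}$-plaques}, and those with fixed $a$ are its \emph{$\mathcal{S}$-plaques}. If it lies within distance $r$ of $z$, then
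\begin{equation}\label{E:nearproduct}
[a,b]=(a,b)+O(\kappa\rho)\quad\text{on $\Pi(z,\rho)$.}
\end{equation}
The \emph{proportion} of a subset of a rectangle or plaque is its normalized measure with respect to $da\,db$, $da$ or $db$. By Theorem \ref{T:facts} (ii) these measures are uniformly comparable to Lebesgue measure and to the leaf volumes, respectively.

We call $r$ \emph{$K$-deficient} if \eqref{E:local} fails for some ball $B\subset Q$ of radius $r$, some $\lambda=\pm r^{-K}$ and some $v$.

\begin{lemma}\label{L:loops}
Let $K\in\mathbb{N}$, and let $r$ be sufficiently small and $K$-deficient. There are a rectangle $\Pi=\Pi(z,cr)$ and functions $F^u,F^s=O(r)$ on $\Pi$ with the following properties. The function $F^u$ is a primitive of $A$ along each $\mathcal{U}$-plaque, $F^s$ is a primitive of $A$ along each $\mathcal{S}$-plaque, and
\[|F^u-F^s|\leq Cr^K\]
outside a set $N$ of proportion at most $Cr^{1/2}$. The constants do not depend on $r$.
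\end{lemma}

\begin{proof}
Let $B$, $\lambda$ and $v$ violate \eqref{E:local}, and normalize $\int_B|v|^2=|B|$. By \eqref{E:pointwise} and the Poincar\'e inequality on $B$,
\begin{equation}\label{E:average}
\frac{1}{|B|}\int_B\big(r^2|D_\lambda v|^2+(|v|-1)^2\big)\leq Cr.
\end{equation}
Let $z$ be the center of $B$, and let $c$ be so small that $\Pi(z,4cr)\subset B$.

Choose $a_1,a_2,b_1,b_2$ independently and uniformly with $|a_i|_\infty,|b_i|_\infty\leq cr$. Let $\gamma:\partial\mathbb{D}\to B$ be the loop with corners $[a_1,b_1]$, $[a_2,b_1]$, $[a_2,b_2]$, $[a_1,b_2]$, where $\mathbb{D}$ is the unit disc. Each side is taken to be the graph, inside its leaf, over a straight segment traversed at constant speed.

For each $\theta$ the random point $\gamma(\theta)$ has a density bounded by $Cr^{-n}$. To see this on the first side, fix $b_1$. The first coordinates of the two endpoints are then independent, with densities $O(r^{-n_u})$, and so any convex combination of them has such a density. Now integrate over $b_1$, using Theorem \ref{T:facts} (ii).

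Choose $\zeta\in B$ uniformly and independently, and extend $\gamma$ to the cone
\[\Gamma(\tau\theta):=(1-\tau)\zeta+\tau\gamma(\theta),\quad0\leq\tau\leq1,\quad\theta\in\partial\mathbb{D}.\]
The map $\Gamma:\overline{\mathbb{D}}\to B$ is $Cr$-Lipschitz, and each of its values has a density bounded by $Cr^{-n}$. Put $\tilde v:=v\circ\Gamma$ and $\tilde A:=\Gamma^\ast A$, and let $\tilde D:=d+i\lambda\tilde A$. By \eqref{E:average} and Markov's inequality, with probability at least $1-Cr^{1/2}$ we have
\[\int_{\mathbb{D}}|\tilde D\tilde v|^2+\int_{\partial\mathbb{D}}\big(|\tilde D\tilde v|^2+(|\tilde v|-1)^2\big)\leq r^{1/2},\]
where on $\partial\mathbb{D}$ only the tangential derivative is meant.

On this event $|\tilde v|\geq3/4$ on $\partial\mathbb{D}$, by the one-dimensional Sobolev inequality. The function $(3/4-|\tilde v|)_+$ therefore vanishes on $\partial\mathbb{D}$, and it is at least $1/4$ on $S=\{|\tilde v|<1/2\}$. Since $W_0^{1,2}(\mathbb{D})\subset L^q(\mathbb{D})$ for every finite $q$, we get $|S|\leq C_qr^{q/4}$. Lemma \ref{L:identity} on $\mathbb{D}$ and Stokes' formula give
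\[\lambda\oint_\gamma A=\oint_{\partial\mathbb{D}}j-\int_{\mathbb{D}}\Imag(\overline{\tilde Dw}\wedge\tilde Dw)-\lambda\int_{\mathbb{D}}\tilde A\wedge d|w|^2.\]
Taking $q=8K$, we conclude that
\[\Big|\oint_\gamma A\Big|\leq C|\lambda|^{-1}+C|S|^{1/2}\leq Cr^K.\]

By Fubini's theorem we can fix $(a_1,b_1)$ so that this bound holds for all $(a_2,b_2)$ outside a set of proportion $Cr^{1/2}$. Let $F^u([a_2,b_2])$ be the integral of $A$ from $[a_1,b_1]$ to $[a_2,b_2]$ along the two sides through $[a_1,b_2]$. Let $F^s([a_2,b_2])$ be the integral along the two sides through $[a_2,b_1]$. These functions have the required properties.
\end{proof}

\section{Approximation by closed forms}\label{S:approx}

The function $F^u$ is smooth along $\mathcal{U}$, and $F^s$ is smooth along $\mathcal{S}$. We show that on a smaller rectangle both are close to one polynomial.

\begin{lemma}\label{L:approx}
Let $m\geq5$, and let $r$ be sufficiently small and $(m+2)$-deficient. There are a rectangle $\Pi'=\Pi(z',\rho')$ with $cr^2\leq\rho'\leq r^2$ and a polynomial $P$ such that
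\begin{equation}\label{E:approx}
|A-dP|\leq r^{m-2}
\end{equation}
on $\Pi'$ outside a set of proportion at most $Cr^{1/4}$. Moreover, $|\nabla^jP|\leq Cr^{-j}$ on $B(z',r)$ for all $j$. The constants depend on $m$ but not on $r$.
\end{lemma}

\begin{proof}
Let $F^u$, $F^s$ and $N$ be given by Lemma \ref{L:loops}. Let $\theta\in(0,1/4)$ be a constant to be fixed below, and define $J$ by $\theta r<\theta^J\leq r$. Put $r':=c'r$, with $c'\leq1$ so small that $\Pi(z',4r')\subset\Pi$ for all $z'\in B(z,r')$.

If $z'$ is chosen uniformly in $B(z,r')$, then the expected proportion of $N$ in $\Pi_j:=\Pi(z',\theta^jr')$ is $O(r^{1/2})$. Since $J=O(\log(1/r))$, we can fix $z'$ so that
\begin{equation}\label{E:sparse}
\text{$N$ has proportion at most $r^{1/4}$ in $\Pi_j$ for all $0\leq j\leq J$.}
\end{equation}

We pass to the coordinates $(a,b)$ at $z'$ and dilate them by $1/r'$, so that $\Pi_j$ has size $\theta^j$. The derivatives of order at least two of the leaves are now $O(r)$, and so are the leafwise derivatives of $F^u$ and $F^s$. Let $P$ be a polynomial of degree at most $m$ whose coefficients are bounded by a fixed constant $\Lambda$. By the chain rule, for small $r$,
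\begin{equation}\label{E:flat}
\text{the leafwise derivatives of order $m+1$ of $F^u-P$ and $F^s-P$ are at most $r^{1/2}$.}
\end{equation}
Here $F^u-P$ is considered on $\mathcal{U}$-leaves as a function of $a$, and $F^s-P$ on $\mathcal{S}$-leaves as a function of $b$.

Put $e_j:=\theta^{j(m+1/2)}$. We construct polynomials $P_j$ of degree at most $m$, with coefficients bounded by $\Lambda$, such that
\begin{equation}\label{E:induction}
|F^s-P_j|\leq e_j\quad\text{on $\Pi_j$ outside a set of proportion $C_\theta r^{1/4}$.}
\end{equation}
We start with $P_0=0$. Suppose that $P_j$ is given for some $j<J$, and write $\rho=\theta^j$ and $e=e_j$. In the induction step we use only that the exceptional proportion in \eqref{E:induction} is at most $1/2$. The constants $C$ and those in $O(\cdot)$ in this step do not depend on $\theta$, $\Lambda$, $j$ or $r$. For small $r$ we have $\rho^{m+1}\leq e$, and $|F^u-F^s|\leq r^{1/2}e$ outside $N$.

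By \eqref{E:sparse}, $|F^u-P_j|\leq2e$ on a subset of $\Pi_j$ of proportion at least $2/5$. So for a proportion at least $1/4$ of all $b$, this bound holds on a fifth of the $\mathcal{U}$-plaque with parameter $b$. We discard those $b$ for which $N$ has proportion greater than $8r^{1/4}$ in the plaque. A proportion at least $1/8$ remains.

By Lemma \ref{L:poly} (ii) the remaining set contains nodes $b_1,\dots,b_\ell$ for interpolation in degree $m$ whose Lagrange polynomials $L_i$ are bounded by $C$ on $\{|b|_\infty\leq2\rho\}$. By \eqref{E:flat} and Lemma \ref{L:poly} (i), on the plaque with parameter $b_i$ we have
\[F^u-P_j=p_i+O(r^{1/2}e),\]
where $p_i$ is a polynomial of degree at most $m$ in the first coordinate, bounded by $Ce$ on $\{|a|_\infty\leq2\rho\}$.

For all $a$ outside a set of proportion $8\ell r^{1/4}$, none of the points $[a,b_i]$ lies in $N$. On the $\mathcal{S}$-plaque of such an $a$ we have $F^s-P_j=q+O(r^{1/2}e)$, where $q$ is a polynomial of degree at most $m$ in the second coordinate. Comparing the two expansions at the points $[a,b_i]$ and using \eqref{E:nearproduct}, we find
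\[q(b_i)=p_i(a)+O\big((\kappa+r^{1/2})e+\kappa\sup|q|\big),\]
with the supremum taken over $\{|b|_\infty\leq2\rho\}$. Lagrange's formula gives first $\sup|q|\leq Ce$, because $\kappa$ is small. It then gives, on the whole plaque,
\[F^s-P_j=R+O\big((\kappa+r^{1/2})e\big),\qquad R(a,b):=\sum_{i=1}^\ell p_i(a)L_i(b).\]

The polynomial $R$ has degree at most $2m$ and is bounded by $Ce$ on a cube of size $\rho$. Let $R'$ be its Taylor polynomial of degree $m$ at the origin, and put $P_{j+1}:=P_j+R'$. The coefficients of $R'$ are at most $Ce\rho^{-m}=C\theta^{j/2}$, so the choice $\Lambda=2C$ works for all $j$. On $\Pi_{j+1}$, outside a set of proportion $8\ell\theta^{-n_u}r^{1/4}$, we obtain
\[|F^s-P_{j+1}|\leq C\big(\theta^{m+1}+\kappa+r^{1/2}\big)e.\]
We fix $\theta$ with $C\theta^{1/2}\leq1/2$. For small $r$ the right hand side is then at most $e_{j+1}$, which completes the induction.

Put $P:=P_J$ and $\Pi':=\Pi_J$. Outside a set of proportion $Cr^{1/4}$, both $|F^s-P|$ and $|F^u-P|$ are at most $2e_J$ on $\Pi'$. So for all plaques of either kind, except for a proportion $Cr^{1/4}$, the corresponding bound holds on half of the plaque. On these plaques \eqref{E:flat} and Lemma \ref{L:poly} (i) bound the leafwise gradient of $F^u-P$, respectively $F^s-P$, by $Ce_J\theta^{-J}\leq Cr^{m-1/2}$.

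In the original coordinates this bound becomes $Cr^{m-3/2}$. The leafwise differentials of $F^u$ and $F^s$ are the restrictions of $A$ to two uniformly transverse subspaces of complementary dimensions, so \eqref{E:approx} follows. The bounds for $\nabla^jP$ follow by undoing the dilation.
\end{proof}

\section{Regularity of the Anosov form}\label{S:regularity}

We now expand the small rectangles of Lemma \ref{L:approx} by the flow. Choose $\tau>0$ such that $d\phi_{-t}|_{E^u}$ and $d\phi_t|_{E^s}$ have norm at most $1/4$ for all $t\geq\tau$. Put $f:=\phi_\tau$, and let $G\geq1$ be a bound for $\|df^{\pm1}\|$. Fix $k\geq5$ with $4^{-k}G\leq1/4$.

Let $W(y)$ be the open ball of a fixed small radius around $y$ in its strong unstable leaf. For a section $\xi$ of $T^\ast M$ over $W(y)$ of class $C^{k-1,1}$ we put
\[\|\xi\|_y:=\sum_{j=0}^k\|\nabla^j\xi\|_{L^\infty(W(y))},\]
with covariant derivatives along the leaf. Since $f^{-1}W(fy)\subset W(y)$, the pushforward $f_\ast\xi$ is defined over $W(fy)$.

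\begin{lemma}\label{L:contraction}
There are $\eta>0$ and $C_0$ with the following property. If $|\xi|\leq\|\alpha\|_\infty+1$ outside a subset of $W(y)$ of relative volume $\eta$, then
\[\|f_\ast\xi\|_{fy}\leq\tfrac12\|\xi\|_y+C_0.\]
\end{lemma}

\begin{proof}
By Leibniz' rule and Theorem \ref{T:facts} (i),
\[\|f_\ast\xi\|_{fy}\leq4^{-k}G\|\xi\|_y+C\|\xi\|_{C^{k-1}(W(y))}.\]
For every $\varepsilon>0$, interpolation gives $\|\xi\|_{C^{k-1}}\leq\varepsilon\|\xi\|_y+C_\varepsilon\sup|\xi|$. Every point of $W(y)$ is within distance $C\eta^{1/n_u}$ of the nonexceptional set, so $\sup|\xi|\leq\|\alpha\|_\infty+1+C\eta^{1/n_u}\|\xi\|_y$. Choose first $\varepsilon$ and then $\eta$ small.
\end{proof}

\begin{lemma}\label{L:choice}
Let $W_0$ be a strong unstable disc that contains a ball of radius $cr^2$ and is contained in one of radius $Cr^2$. Let $N_0\subset W_0$ have relative volume at most $Cr^{1/4}$. Put $i_1:=\lceil2\log_2(1/r)\rceil$, and let $i_1\leq i_2\leq C\log(1/r)$. For small $r$ there is $y\in W_0$ such that for all $i_1\leq i\leq i_2$ we have $W(f^iy)\subset f^iW_0$, and $f^iN_0$ has relative volume at most $r^{1/8}$ in $W(f^iy)$.
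\end{lemma}

\begin{proof}
Choose $y$ uniformly in the middle half of the inscribed ball. For $i\geq i_1$ the set $B_i(y):=f^{-i}W(f^iy)$ has diameter $O(r^4)$, so it lies in $W_0$. The relation $y'\in B_i(y)$ is symmetric. By Theorem \ref{T:facts} (iii) it implies that $B_i(y)$ and $B_i(y')$ have comparable volumes. Fubini's theorem shows that the expected relative volume of $N_0$ in $B_i(y)$ is $O(r^{1/4})$. By Theorem \ref{T:facts} (iii) again, the same is true for $f^iN_0$ in $W(f^iy)$. Now apply Markov's inequality and sum over $i$.
\end{proof}

We are ready to prove Proposition \ref{P:local}.

\begin{proof}
We show that if $m$ is large and there are arbitrarily small $(m+2)$-deficient numbers $r$, then $\alpha$ is closed. This proves the proposition with $K=m+2$. For each such $r$ let $\Pi'$ and $P$ be as in Lemma \ref{L:approx}. Near $\Psi(\Pi'\times\{0\})$ we define a smooth form $\beta$ by $\Psi^\ast\beta=dt-dP$.

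\emph{Step 1: $\alpha$ is of class $C^2$.} Choose a $\mathcal{U}$-plaque of $\Pi'$ on which \eqref{E:approx} fails only on a proportion $Cr^{1/4}$, and lift it to a strong unstable disc $W_0$. Then $|\alpha-\beta|\leq Cr^{m-2}$ on $W_0$ outside a set $N_0$ as in Lemma \ref{L:choice}. The $C^k$ norm of $\beta$ over $W_0$ is at most $C_mr^{-k-1}$, and each application of $f_\ast$ multiplies this norm by at most a constant independent of $m$. So there is an integer $p$, \emph{independent of $m$}, such that for small $r$ the $C^k$ norm of $f_\ast^{i_1}\beta$ over $f^{i_1}W_0$ is at most $r^{-p}$. We choose $p$ to serve also for the reversed flow, put $i_2:=i_1+\lceil p\log_2(1/r)\rceil$, and fix $m\geq5$ so large that
\begin{equation}\label{E:choiceofm}
G^{2i_2}r^{m/2-3}\leq r\quad\text{for all small $r$.}
\end{equation}

Let $y$ be given by Lemma \ref{L:choice}. Since $f_\ast\alpha=\alpha$, inequality \eqref{E:choiceofm} shows that for $i_1\leq i\leq i_2$ we have $|f_\ast^i\beta-\alpha|\leq Cr$ on $W(f^iy)$ outside a set of relative volume $r^{1/8}$. Lemma \ref{L:contraction} therefore applies at each of these times, and
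\[\|f_\ast^{i_2}\beta\|_{f^{i_2}y}\leq2^{i_1-i_2}r^{-p}+2C_0\leq1+2C_0.\]
Let $r\to0$ along a subsequence for which $f^{i_2}y$ converges to a point $y_\ast$. By Theorem \ref{T:facts} (i), the Arzel\`a--Ascoli theorem and the continuity of $\alpha$, the restriction of $\alpha$ to $W(y_\ast)$ is of class $C^{k-1,1}$ and has finite norm.

Let $V\subset W(y_\ast)$ be the concentric ball of half the radius. The norms $\|\alpha\|_{fy}$, $y\in V$, are bounded. By Lemma \ref{L:contraction}, so are the norms $\|\alpha\|_{f^iy}$ for $i\geq1$. Applying $\phi_t$ with $\tau\leq t\leq2\tau$, we get a uniform bound for $\|\alpha\|_y$ on $\bigcup_{t\geq2\tau}\phi_tV$. This set is dense by Theorem \ref{T:facts} (iv), so by Arzel\`a--Ascoli the bound holds for all $y\in M$.

By invariance, $\alpha$ is then uniformly $C^{k-1,1}$ along the weak unstable leaves. The same argument for the reversed flow, starting from an $\mathcal{S}$-plaque, shows that it is uniformly $C^{k-1,1}$ along the strong stable leaves. Journ\'e's theorem, \cite{Journe}, states that a function which is uniformly $C^{l,\gamma}$, $0<\gamma<1$, along two transverse continuous foliations with uniformly smooth leaves is of class $C^{l,\gamma}$. Hence $\alpha$ is of class $C^2$.

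\emph{Step 2: $d\alpha=0$.} Now $A$ is of class $C^2$, and $|\nabla^2(A-dP)|\leq Cr^{-3}$ near $\Pi'$. Consider the cube of side $r^{m/2}$ around a point $x\in\Pi(z',\rho'/2)$. By Fubini's theorem and Markov's inequality, for all $x$ outside a set of proportion $Cr^{1/4}$ the bound \eqref{E:approx} holds on at least half of this cube. For these $x$, Lemma \ref{L:poly} (i) with $m$ replaced by $1$ gives
\[|dA(x)|=|d(A-dP)(x)|\leq C\big(r^{m-2}r^{-m/2}+r^{-3}r^{m/2}\big)\leq Cr^{m/2-3}.\]

Choose a $\mathcal{U}$-plaque of $\Pi(z',\rho'/2)$ on which this fails only on a proportion $Cr^{1/4}$, lift it, and apply Lemma \ref{L:choice}. The $2$-form $d\alpha$ is invariant. So \eqref{E:choiceofm} gives $|d\alpha|\leq Cr$ on $W(f^{i_1}y)$ outside a set of relative volume $r^{1/8}$. In the limit $r\to0$ we find a strong unstable ball at all points of which $d\alpha$ vanishes. By invariance, continuity and Theorem \ref{T:facts} (iv), $d\alpha=0$ on $M$.
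\end{proof}

\section{Flows of low regularity}\label{S:low}

Theorem \ref{T:C1} needs only one derivative. The next result shows that Theorem \ref{T:main} needs more.

\begin{theorem}\label{T:low}
For every $\beta\in(0,1)$ there is a transitive volume preserving Anosov flow of class $C^{1+\beta}$ in dimension three for which $\mathcal{L}$ has a spectral gap but does not have compact resolvent.
\end{theorem}

\begin{proof}
Let $T\in SL_2(\mathbb{Z})$ be hyperbolic, acting on $\mathbb{T}^2$ with entropy $h$. A Markov partition gives a finite-to-one coding of $T$, and the coding space contains irreducible subshifts of finite type with entropies $h'<h$ arbitrarily close to $h$, see \cite{KH}. The image $\nu$ of the Parry measure of such a subshift is $T$-invariant and has nowhere dense support. It satisfies $\nu(B(x,\delta))\leq C\delta^{2h'/h}$, because a ball of radius $e^{-hi}$ meets boundedly many two-sided cylinders of length $2i$.

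Choose two such measures $\nu_1$ and $\nu_2$ with different entropies, both larger than $(1+\beta)h/2$. Let $g$ be the solution of $\Delta g=\nu_1-\nu_2$ with mean zero, and put $\omega:=\ast dg$. Then $d\omega=\nu_1-\nu_2\neq0$. The Green function has derivatives of order $j=1,2$ bounded by $C|x|^{-j}$, so the bounds on $\nu_1$ and $\nu_2$ imply that $\omega$ is of class $C^\beta$.

The form $T^\ast\omega-\omega$ is closed. Since $T^\ast-1$ is invertible on constant $1$-forms, we can add a constant form to $\omega$ so that
\[T^\ast\omega-\omega=dR\]
for a function $R\geq1$ of class $C^{1+\beta}$.

Let $M$ be the mapping torus of $T$, with suspension coordinate $s\in[0,1]$. Choose $\zeta\geq0$ in $C_c^\infty(0,1)$ with integral one, and put $\varrho(x,s):=1+\zeta(s)(R(x)-1)$ and $X:=\varrho^{-1}\partial_s$. The flow of $X$ is a $C^{1+\beta}$ time change of the suspension flow, so it is a transitive Anosov flow. It preserves $\varrho\,dx\,ds$, and its return time to $\{s=0\}$ is $R$.

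The covering $(x,t)\mapsto\phi_t(x,0)$ has the deck transformation $(x,t)\mapsto(Tx,t-R(x))$, which preserves $dt+\omega$. This form therefore descends to a continuous invariant form with value one on $X$. Such a form vanishes on $E^s\oplus E^u$, so it equals $\alpha$. Thus $\alpha$ is not closed, but it is closed in every flow chart over a cube that misses $\supp\nu_1\cup\supp\nu_2$. The claim follows from Theorem \ref{T:C1} and Proposition \ref{P:noncompact}.
\end{proof}

\appendix

\section{Polynomials on sets of positive measure}\label{S:poly}

We use the Remez inequality in several variables, \cite{BG}. If $I\subset\mathbb{R}^l$ is a cube and $E\subset I$ satisfies $|E|\geq c|I|$, then $\sup_I|p|\leq C\sup_E|p|$ for all polynomials $p$ of degree at most $m$, where $C=C(c,l,m)$.

\begin{lemma}\label{L:poly}
Let $I$ be a cube of side $\rho$, and let $E\subset I$ satisfy $|E|\geq c|I|$. The following statements hold with a constant $C=C(c,l,m)$.
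\begin{enumerate}
\item[(i)] If $|\nabla^{m+1}g|\leq L$ on $I$, then there is a polynomial $p$ of degree at most $m$ with $|g-p|\leq CL\rho^{m+1}$ on $I$. If in addition $|g|\leq e$ on $E$, then
\[|p|+\rho|\nabla g|\leq C(e+L\rho^{m+1})\quad\text{on $I$.}\]
\item[(ii)] The set $E$ contains a system of nodes for interpolation by polynomials of degree at most $m$ whose Lagrange polynomials are bounded by $C$ on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) take the Taylor polynomial at the center. Apply the Remez inequality to it, and use the equivalence of norms on the space of polynomials to bound its gradient. For (ii) choose nodes in $E$ for which the modulus of the Vandermonde determinant is at least half of its supremum, which is positive. By Cramer's rule the Lagrange polynomials are bounded by $2$ on $E$, and the Remez inequality bounds them on $I$.
\end{proof}

\end{document}
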